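\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathsf d}
\newcommand{\mom}{\mathbf m}

\begin{document}

\title[The exact rate of chaos propagation]{The exact rate of uniform in time chaos propagation for Boltzmann collision processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the marginals of Kac's particle system approach tensor powers of the solution of the spatially homogeneous Boltzmann equation, uniformly in time. The particles start independently with any law $f_0$ of finite energy. After normalization the rate is $\eps_N=\int |v|^2\min(1,|v|^2/N)\,df_0$. (1) For hard spheres and cutoff hard potentials in dimension at least three, the $\ell$-particle error is at most $C\ell^2\eps_N$ \emph{in total variation}, with $C$ independent of $f_0$. (2) For Maxwell molecules, with or without cutoff, the rate $\eps_N$ holds for smooth observables. (3) In both cases the one-particle error is at least $c\,\eps_N-C/N$. The rate $1/N$ therefore holds if and only if $f_0$ has a finite fourth moment. In total variation the factor $\ell^2$ is also optimal. The proofs rest on second-order stability estimates for the Boltzmann flow which lose no power of the perturbation and are linear in the fourth moment.
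\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Boltzmann equation}

Let $d\sigma$ be the uniform probability on $\mathbb S^{d-1}$, $d\ge2$. A collision turns $(v,v_*)$ into
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Put $\Delta\psi=\psi(v')+\psi(v'_*)-\psi(v)-\psi(v_*)$. We study probability measure solutions of
\begin{equation}\label{BE}
\partial_tf_t=Q(f_t,f_t),\qquad \la Q(f,g),\psi\ra=\frac12\iiint B\,\Delta\psi\,d\sigma\,f(dv)\,g(dv_*).
\end{equation}
Here $B=|v-v_*|^\gamma b(\cos\theta)$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. We consider two classes of kernels.
\begin{itemize}
\item[\bf(HP)] \emph{Hard potentials with cutoff}: $d\ge3$, $0<\gamma\le1$ and $0<\inf b\le\sup b<\infty$. Hard spheres correspond to $\gamma=1$ and constant $b$.
\item[\bf(MM)] \emph{Maxwell molecules}: $d\ge2$, $\gamma=0$, $b\ge0$ vanishes for $\theta>\pi/2$, and $0<\int b\,\theta\,d\sigma<\infty$. After the usual symmetrization $\sigma\to-\sigma$, this covers true Maxwell molecules and the kernel $B=1$.
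\end{itemize}
Solutions are always required to conserve momentum and energy. A probability measure is \emph{normalized} if it has mean $0$ and $\int|v|^2=1$. Any finite energy law other than a Dirac mass can be normalized by an affine map. If its variance is $T$, this only multiplies time by $T^{\gamma/2}$.

\subsection{The many-particle system}

Kac's process \cite{Kac} is the Markov process $(V_t)$ on $(\R^d)^N$ with generator
\[
G^N\phi(V)=\frac1N\sum_{i<j}\int B(v_i-v_j,\sigma)\,\big[\phi(V^\sigma_{ij})-\phi(V)\big]\,d\sigma ,
\]
where $V^\sigma_{ij}$ results from $V$ by a collision of the pair $(v_i,v_j)$. We write $f^N_t$ for its law and $\Pi_\ell f^N_t$ for the law of the first $\ell$ velocities. Propagation of chaos is the convergence $\Pi_\ell f^N_t\to f_t^{\otimes\ell}$ as $N\to\infty$.

When $b$ is unbounded in {\bf(MM)}, $f_t$ and $f^N_t$ denote weak limits of the corresponding objects for $\min(b,n)$, along a sequence $n\to\infty$. See \cite{TV,CF} for uniqueness in the physical case. Our estimates hold for any such limit.

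\subsection{Goals, earlier results and method}

The qualitative theory is due to Kac \cite{Kac}, McKean \cite{McK}, Gr\"unbaum \cite{Gru} and Sznitman \cite{Sz}. For \emph{bounded} kernels and \emph{bounded} times, the error is $O(\ell^2/N)$ in total variation \cite{GM,PPS}.

Mischler and Mouhot \cite{MM10} gave the first estimates for unbounded kernels that are uniform in time. Their main theorem concerns compactly supported $f_0$. It gives a rate slower than any power of $N$ for hard spheres and Lipschitz observables, and states the rate $N^{-2/d+\delta}$ for Maxwell molecules and smooth observables. They ask how few moments are needed and what the optimal rate is. Their program is developed further in \cite{MM13}.

For hard spheres, Norris \cite{No} then obtained the Wasserstein rate $N^{-1/d}$ for the empirical measure on bounded time intervals; see also \cite{LXZ1}. The strongest uniform in time result known to us is Heydecker's \cite{He}. Given enough moments, the empirical measure stays within $N^{-1/d+\delta}$ of the Boltzmann flow started from its own initial value. Given a moment of order $k>2$, the marginals are chaotic in a Wasserstein distance at a rate $N^{-\beta}$, for some unspecified $\beta>0$. For Maxwell molecules, Cortez and Fontbona \cite{CF} proved a uniform in time rate close to $N^{-1/3}$ for the squared distance $W_2^2$, for data with high moments. The recent works \cite{FM,LXZ2} treat soft potentials.

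Our goal is to answer both questions of \cite{MM10}. We keep the comparison of generators of \cite{Gru,MM10} and combine it with three ingredients.
\begin{enumerate}
\item We never estimate the distance from the initial empirical measure to $f_0$, which is the dominant error in \cite{MM10}. We sample the particles one at a time, so that first-order terms have mean zero. This is Lindeberg's device. It was used for mean-field diffusions in \cite{CST} and, uniformly in time, in \cite{DT}. Rates $1/N$ were derived from second derivatives of a kinetic flow, on bounded time intervals, by Kolokoltsov \cite{Ko}.
\item We prove that the remainder in the linearization of the Boltzmann flow is exactly quadratic, uniformly in time, with a constant \emph{linear in the fourth moment}. The estimates of \cite{MM10,MM13} have exponents below $2$ and, for hard spheres, involve high moments.
\item Because of this linear dependence, we can truncate at $|v|^2=N$ without loss and reach all data of finite energy.
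\end{enumerate}
The lower bound comes from the fluctuations of the total energy, which the dynamics never forgets.

\subsection{Main results}

Let $\la v\ra=(1+|v|^2)^{1/2}$. For normalized $f_0$, set
\[
\eps_N=\int_{\R^d}|v|^2\min\Big(1,\frac{|v|^2}N\Big)\,f_0(dv).
\]
Then $\eps_N\to0$ by dominated convergence. Also $1/(4N)\le\eps_N\le1$, since at least half of the energy lies in $\{|v|^2\ge1/2\}$.

\begin{theo}\label{main}
There are constants $c,C>0$, depending only on $d$ and $B$, such that the following holds for every normalized $f_0$, with $f^N_0=f_0^{\otimes N}$, and all $1\le\ell\le N$.
\begin{itemize}
\item[(i)] Under {\bf(HP)},
\[
\sup_{t\ge0}\big\|\Pi_\ell f^N_t-f_t^{\otimes\ell}\big\|_{TV}\le C\,\ell^2\,\eps_N .
\]
\item[(ii)] Under {\bf(MM)}, for all $\xi_1,\dots,\xi_\ell\in\R^d$,
\[
\sup_{t\ge0}\Big|\big\la \Pi_\ell f^N_t-f_t^{\otimes\ell},e^{-i\sum_j\xi_j\cdot v_j}\big\ra\Big|\le C\,W(\xi)\,\eps_N,
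\]
where $W(\xi)=\big(\sum_j\la\xi_j\ra^2\big)^2\big(1+\log\max_j\la\xi_j\ra\big)$.
\item[(iii)] Under {\bf(HP)} or {\bf(MM)},
\[
\liminf_{t\to\infty}\big\la\Pi_1f^N_t-f_t,e^{-|v|^2}\big\ra\ge c\,\eps_N-\frac CN .
\]
\item[(iv)] Under {\bf(HP)}, let $f_0=\frac12(\delta_a+\delta_{-a})$ with $|a|=1$, so that $\eps_N=1/N$. Then, at time $t=1$ and for $\ell\ge2$,
\[
\big\|\Pi_\ell f^N_1-f_1^{\otimes\ell}\big\|_{TV}\ge c\min(1,\ell^2/N).
\]
\end{itemize}
\end{theo}

\begin{rems}
(a) Under {\bf(HP)}, parts (i) and (iii) give, with new constants independent of $f_0$,
\[
c\,\eps_N\le\frac1N+\sup_{t\ge0}\|\Pi_1f^N_t-f_t\|_{TV}\le C\,\eps_N .
\]
The term $1/N$ is needed, since the error vanishes for Maxwellian $f_0$.

(b) Since $N\eps_N$ increases to $\int|v|^4df_0$, the uniform in time rate is $O(1/N)$ if and only if the fourth moment is finite. If $f_0(|v|>r)\asymp r^{-k}$, the exact rate is $N^{1-k/2}$ for $2<k<4$ and $N^{-1}\log N$ for $k=4$.

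(c) The observables used for Maxwell molecules in \cite{MM10} are tensor products of functions with $\int(1+|\xi|^4)|\hat\varphi|\,d\xi\le1$. For these, (ii) gives the bound $C\ell^2\eps_N\log(e/\eps_N)$: use the trivial bound $2$ when $\max_j\la\xi_j\ra>\eps_N^{-1/4}$, and (ii) otherwise. The logarithm disappears if the weight $1+|\xi|^4$ is multiplied by $1+\log\la\xi\ra$.
\end{rems}

\subsection{Some open questions}

We do not treat hard spheres in dimension two, where the relaxation theorem that we use is not available, nor hard potentials without cutoff. For Maxwell molecules we do not obtain total variation bounds. Our bounds are informative only for $\ell\ll\eps_N^{-1/2}$, whereas the Wasserstein bounds of \cite{MM13,He} cover all $\ell\le N$. Part (iv) forbids a better range in total variation for general data, but a better range may hold for smooth densities.

\subsection{Plan of the paper}

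Section~\ref{s2} sets up the framework. Section~\ref{s3} derives the upper bound from a list of assumptions, which are verified for Maxwell molecules in Section~\ref{s4} and for hard potentials in Section~\ref{s5}. Section~\ref{s6} proves the lower bounds and a relaxation estimate in total variation.

\section{The abstract setting}\label{s2}

From now on $b$ is bounded, and $\bar b=\int b\,d\sigma$. Under {\bf(MM)} all constants will depend only on $d$, an upper bound for $\int b\,\theta\,d\sigma$ and a lower bound for $\int b\,\theta^2d\sigma$. They are therefore uniform in the cutoff, and the estimates pass to weak limits. The positive constants $c,C,\lambda$ may change from line to line.

\subsection{The functional framework}

Let $\MM_k$ be the space of signed measures with $\|h\|_k=\int\la v\ra^kd|h|<\infty$, so that $\|\cdot\|_0=\|\cdot\|_{TV}$. Let $\MM_\infty=\bigcap_k\MM_k$ and $\mom(h)=\la h,(1,v,|v|^2)\ra$. The operator $Q$ is symmetric and satisfies
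\begin{equation}\label{Qb}
\|Q(g,h)\|_k\le C_{k,\bar b}\big(\|g\|_{k+\gamma}\|h\|_0+\|g\|_0\|h\|_{k+\gamma}\big),\qquad \mom(Q(g,h))=0 .
\end{equation}
We work in the convex set
\[
\KK=\Big\{\mu\in\MM_\infty\text{ a probability}:\ |\la\mu,v\ra|\le\tfrac12,\ \ \tfrac12\le\la\mu,|v|^2\ra\le3\Big\}.
\]
Its elements have variance at least $1/4$. The Maxwellian with the same mean and energy as $\mu$ is denoted by $M_\mu$.

\subsection{The evolution semigroups}

Every probability $\mu$ of finite energy gives rise to a unique conservative solution $f_t=S_t\mu$ of \eqref{BE}. This is classical for $\gamma=0$, and is \cite[Theorem 1.5]{LM1} for $\gamma>0$. Moments propagate. Hence $S_t$ preserves $\KK$, and by \eqref{Qb} the solution is smooth in time in every $\MM_k$ when $\mu\in\KK$. By compactness and uniqueness, $S_t$ is weakly continuous on sets of bounded third moment. This gives the measurability needed below.

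For $\mu\in\KK$, let $U_\mu(t,s)$ be the solution operator on $\MM_\infty$ of the linearized equation $\partial_th=2Q(f_t,h)$. It is given by a measurable kernel and conserves $\mom$. For $\gamma=0$ this is clear, because the generator is bounded on each $\MM_k$. For $\gamma>0$ see Section~\ref{s53}. Differentiating \eqref{BE} in time gives
\begin{equation}\label{dt}
\partial_tf_t=U_\mu(t,0)\,Q(\mu,\mu).
\end{equation}

\subsection{Observables and comparison of the generators}

Fix a continuous $\varphi:(\R^d)^\ell\to\mathbb C$ with $|\varphi|\le1$. Define
\begin{align*}
\Phi_t(\mu)&=\la (S_t\mu)^{\otimes\ell},\varphi\ra,\\
D\Phi_t(\mu)[h]&=\sum_{j=1}^\ell\big\la f_t^{\otimes(j-1)}\otimes U_\mu(t,0)h\otimes f_t^{\otimes(\ell-j)},\varphi\big\ra,\\
\RR_t(\mu,\mu')&=\Phi_t(\mu')-\Phi_t(\mu)-D\Phi_t(\mu)[\mu'-\mu].
\end{align*}
Let $g_t=S_t\mu'$, $\dd_t=g_t-f_t$ and $\zeta_t=\dd_t-U_\mu(t,0)\dd_0$. Telescoping twice, and omitting the index $t$ on the right, we get
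\begin{multline}\label{tensor}
\RR_t(\mu,\mu')=\sum_j\la f^{\otimes(j-1)}\otimes\zeta\otimes f^{\otimes(\ell-j)},\varphi\ra\\
+\sum_{i<j}\la g^{\otimes(i-1)}\otimes\dd\otimes f^{\otimes(j-i-1)}\otimes\dd\otimes f^{\otimes(\ell-j)},\varphi\ra .
\end{multline}

Write $\mu^N_V=N^{-1}\sum_i\delta_{v_i}$ and $\mu^N_t=\mu^N_{V_t}$, and let $\E_V$ be the expectation for the process started from $V$. Collisions conserve $\mom(\mu^N_t)$. A collision changes $\mu^N_V$ by $h/N$, where
\begin{equation}\label{hcoll}
h=\delta_{v'}+\delta_{v'_*}-\delta_v-\delta_{v_*}.
\end{equation}
Define the consistency error
\[
\EE_t(V)=\frac1N\sum_{i<j}\int B(v_i-v_j,\sigma)\,\RR_t\big(\mu^N_V,\mu^N_{V^\sigma_{ij}}\big)\,d\sigma .
\]
The following lemma is the scheme of \cite{Gru,MM10}.

\begin{lem}\label{compare}
If $\mu^N_V\in\KK$, then
\begin{equation}\label{duh}
\E_V\Phi_0(\mu^N_t)-\Phi_t(\mu^N_V)=\int_0^t\E_V\,\EE_{t-s}(V_s)\,ds .
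\end{equation}
If $V$ has a symmetric law $f^N$, then
\begin{equation}\label{comb}
|\la\Pi_\ell f^N,\varphi\ra-\E\,\Phi_0(\mu^N_V)|\le\ell^2/N .
\end{equation}
\end{lem}

\begin{proof}
The sum over $i<j$ of the increments $h/N$, integrated against $N^{-1}B\,d\sigma$, is $Q(\mu^N_V,\mu^N_V)$. By \eqref{dt}, it follows that
\[
G^N[\Phi_t(\mu^N_\cdot)](V)-\partial_t\Phi_t(\mu^N_V)=\EE_t(V).
\]
The process stays on an energy sphere, where the jump rates are bounded. We may therefore differentiate $s\mapsto\E_V\Phi_{t-s}(\mu^N_s)$, which gives \eqref{duh}.

Next, $\Phi_0(\mu^N_V)$ is the average of $\varphi(v_{i_1},\dots,v_{i_\ell})$ over independent uniform indices. Two of these indices coincide with probability at most $\ell^2/(2N)$. This gives \eqref{comb}.
\end{proof}

\section{The abstract theorem}\label{s3}

\subsection{Assumptions}

Let $f_0^R$ be the image of $f_0$ under $v\mapsto v\mathbf 1_{|v|^2\le R}$, and let $e_R=\int_{|v|^2>R}|v|^2df_0$. If $f_0$ is normalized, $R\ge1$ and $e_R\le1/4$, then $f_0^R\in\KK$. In the assumptions below, $A\ge\ell^2$ is a constant and $t\ge0$ is arbitrary.

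\begin{itemize}
\item[\bf(A1)] {\bf Moments.} If $\mu^N_V\in\KK$, then $\E_V\|\mu^N_t\|_4\le C(1+\|\mu^N_V\|_4e^{-\lambda t})$.
\item[\bf(A2)] {\bf Consistency.} If $\mu^N_V\in\KK$, then
\[
\int_0^t\E_V|\EE_{t-s}(V_s)|\,ds\le A\,\|\mu^N_V\|_4/N .
\]
\item[\bf(A3)] {\bf Second-order stability.} If $\mu$ and $\mu'=\mu+h/N$ belong to $\KK$ and $\|h\|_0\le4$, then
\[
|\RR_t(\mu,\mu')|\le A\,(\|\mu\|_4+\|h\|_4)/N^2 .
\]
\item[\bf(A4)] {\bf Stability under truncation.} If $f_0$ is normalized, $R\ge1$ and $e_R\le1/4$, then $|\Phi_t(f_0)-\Phi_t(f_0^R)|\le A\,e_R$.
\item[\bf(A5)] {\bf Relaxation.} If $\mu\in\KK$, then $|\Phi_t(\mu)-\Phi_0(M_\mu)|\le A\,\|\mu\|_4\,e^{-\lambda t}$.
\end{itemize}
Assumptions {\bf(A1)} and {\bf(A5)} will serve for the lower bound.

\subsection{Statement of the result}

\begin{theo}\label{abs}
Assume {\bf(A2)}--{\bf(A4)}. There is an absolute constant $C$ such that, for normalized $f_0$ and $f_0^N=f_0^{\otimes N}$,
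\[
\sup_{t\ge0}|\la\Pi_\ell f^N_t-f_t^{\otimes\ell},\varphi\ra|\le CA\,\eps_N .
\]
\end{theo}

\subsection{Proof of Theorem \ref{abs}}

The left-hand side is at most $2$. So we may assume $\eps_N\le1/400$, and then $N\ge100$.

\smallskip\noindent{\sl Step 1. Truncation.}
Let $g$ be the truncation $f_0^R$ at level $R=N$. Then $e_N\le\eps_N$ and
\begin{equation}\label{g4}
\|g\|_4\le3+N\eps_N\le13N\eps_N .
\end{equation}
Truncation modifies one of the $N$ initial velocities with probability at most $Nf_0(|v|^2>N)\le\eps_N$. Replacing $f_0$ by $g$ thus changes $\la\Pi_\ell f^N_t,\varphi\ra$ by at most $2\eps_N$. By {\bf(A4)}, it changes $\Phi_t(f_0)$ by at most $A\eps_N$. It remains to prove the bound $CA\|g\|_4/N$ for the initial law $g^{\otimes N}$.

\smallskip\noindent{\sl Step 2. Sampling.}
Let $v_1,\dots,v_N$ be independent with law $g$, and set
\[
\nu_i=g+\frac1N\sum_{j\le i}(\delta_{v_j}-g),\qquad 0\le i\le N .
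\]
These are probability measures, with $\nu_0=g$, $\nu_N=\mu^N_V$ and $\E\|\nu_i\|_4=\|g\|_4$. Let $\tau$ be the first $i$ such that $|\mom(\nu_i-g)|>1/8$, and $\tau=\infty$ if there is none. The sequence $\mom(\nu_i-g)$ is a martingale whose increments have variance at most $C\|g\|_4/N^2$. Kolmogorov's inequality gives
\begin{equation}\label{tau}
\PP(\tau\le N)\le C\|g\|_4/N .
\end{equation}

The mean of $g$ has norm at most $\eps_N$, and its energy lies in $[1-\eps_N,1]$. Since $|v_i|^2\le N$, one step changes the mean by at most $N^{-1/2}+N^{-1}$, and the energy by an amount in $[-1/N,1]$. Hence $\nu_i\in\KK$ for all $i\le\tau\wedge N$.

On the event $\{\tau\ge i\}$ we have
\[
\Phi_t(\nu_i)-\Phi_t(\nu_{i-1})=\tfrac1ND\Phi_t(\nu_{i-1})[\delta_{v_i}-g]+\RR_t(\nu_{i-1},\nu_i).
\]
This event is determined by $v_1,\dots,v_{i-1}$. Given these velocities, the first term has mean zero by linearity. By {\bf(A3)}, the second term contributes at most $3A\|g\|_4/N^2$ in expectation. Summing over $i$ and using \eqref{tau}, we get
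\[
|\E\,\Phi_t(\mu^N_V)-\Phi_t(g)|\le3A\|g\|_4/N+2\PP(\tau\le N)\le CA\|g\|_4/N .
\]

\smallskip\noindent{\sl Step 3. Dynamics.}
On $\{\tau>N\}$ we have $\mu^N_V\in\KK$, so \eqref{duh} and {\bf(A2)} apply. Together with \eqref{comb} and \eqref{tau}, they give
\[
|\la\Pi_\ell f^N_t,\varphi\ra-\E\,\Phi_t(\mu^N_V)|\le\ell^2/N+CA\|g\|_4/N .
\]
Adding the bounds of Steps 2 and 3 and using \eqref{g4} finishes the proof. \qed

\section{Maxwell molecules}\label{s4}

\subsection{Statement of the result}

\begin{theo}\label{thMM}
Under {\bf(MM)}, assumptions {\bf(A1)}--{\bf(A5)} hold for $\varphi=e^{-i\sum_j\xi_j\cdot v_j}$, with $A=CW(\xi)$.
\end{theo}

Together with Theorem~\ref{abs}, this proves Theorem~\ref{main}(ii). Throughout this section we write
\[
c_\theta=\cos\tfrac\theta2,\qquad s_\theta=\sin\tfrac\theta2,\qquad \Xi=\max_j\la\xi_j\ra,\qquad W_0=\Big(\sum_j\la\xi_j\ra^2\Big)^2 .
\]
A translation multiplies every quantity in {\bf(A2)}--{\bf(A5)} by a phase. For $\mu\in\KK$, centering changes the weights $\la v\ra$ only by bounded factors. We may therefore center $\mu$ whenever convenient.

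\subsection{Estimates in Fourier variables}

We use the norms of \cite{GTW,TV}, restricted to a ball:
\[
|H|_k=\sup_{0<|\eta|\le\Xi}|H(\eta)|/|\eta|^k .
\]
Put $\eta^\pm=(\eta\pm|\eta|\sigma)/2$ and $H^\pm=H(\eta^\pm)$. In this subsection $\theta$ is the angle between $\sigma$ and $\eta$, so that $|\eta^+|=c_\theta|\eta|$ and $|\eta^-|=s_\theta|\eta|$.

By Bobylev's identity \cite{Bo}, the function $F_t(\eta)=\int e^{-iv\cdot\eta}df_t$ solves $\partial_tF=\int b\,(F^+F^--F)\,d\sigma$. Set
\[
\mathcal L_{F,G}H=\int b\,(H^+F^-+G^+H^--H)\,d\sigma .
\]
For perturbations of zero mass, the linearized equation is $\partial_tH=\mathcal L_{F,F}H$.

Let $\lambda_k=\int b\,(1-c_\theta^k-s_\theta^k)\,d\sigma$. Then $\lambda_2=0$, while $\lambda_3$ and $\lambda_4$ are comparable to $\int b\,\theta^2d\sigma$. If $|F|,|G|\le1$ and $\partial_tH=\mathcal L_{F,G}H+r$, then
\begin{equation}\label{maxp}
|H_t|_k\le e^{-\lambda_kt}|H_0|_k+\int_0^te^{-\lambda_k(t-s)}|r_s|_k\,ds .
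\end{equation}
Indeed, the equation is closed on the ball $|\eta|\le\Xi$. The Duhamel series for $e^{\bar bt}H_t$ is dominated term by term by the one with $F=G=1$, and $\mathcal L_{1,1}|\eta|^k=-\lambda_k|\eta|^k$.

\begin{lem}\label{four}
Let $\mu,\mu'$ be centered probabilities of energy at most $3$. Let $F,G$ be the Fourier transforms of the corresponding solutions, and $D=G-F$. Let $H$ solve $\partial_tH=\mathcal L_{F,F}H$ with $H_0=D_0$, and put $\Omega=D-H$. Then
\begin{equation}\label{f1}
|D_t|_2\le|D_0|_2,\qquad |\Omega_t|_4\le C\int_0^te^{-\lambda_4(t-s)}|D_s|_2^2\,ds .
\end{equation}
Suppose in addition that $\mu,\mu'\in\MM_\infty$ have the same energy, and let $P_t$ be the quadratic Taylor polynomial of $D_t$ at $0$. Then
\begin{equation}\label{f2}
|D_t|_2\le C\,\Xi\,e^{-\lambda t}\big(|D_0|_2+|D_0-P_0|_3\big).
\end{equation}
\end{lem}

\begin{proof}
We have
\[
\partial_tD=\mathcal L_{F,G}D,\qquad \partial_t\Omega=\mathcal L_{F,F}\Omega+\int b\,D^+D^-d\sigma .
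\]
The last term has $|\cdot|_4$ norm at most $|D|_2^2\int b\,c_\theta^2s_\theta^2\,d\sigma$. So \eqref{f1} follows from \eqref{maxp}.

For \eqref{f2} we subtract the Taylor polynomial, as in \cite{CGT,MM10}. The quadratic form $P_t$ is traceless, and identifying the terms of order two gives $\partial_tP=\mathcal L_{1,1}P$. Now $P^++P^-=\frac12(P(\eta)+|\eta|^2P(\sigma))$. At fixed $\theta$, the average of $|\eta|^2P(\sigma)$ is $(1-\frac d{d-1}\sin^2\theta)P(\eta)$. Hence
\[
P_t=e^{-\lambda_*t}P_0,\qquad \lambda_*=\frac d{2(d-1)}\int b\sin^2\theta\,d\sigma .
\]
Next, $\partial_t(D-P)=\mathcal L_{F,G}(D-P)+r$, where
\[
r=\int b\,\big[P^+(F^--1)+(G^+-1)P^-\big]\,d\sigma .
\]
Since $|F-1|+|G-1|\le C|\eta|$, we have $|r_t|_3\le C|P_t|_2\int b\,\theta\,d\sigma$. Apply \eqref{maxp} with $k=3$. We conclude with $|P_0|_2\le|D_0|_2$ and $|\cdot|_2\le\Xi\,|\cdot|_3$.
\end{proof}

\subsection{Proof of (A1)}

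For $R\ge0$ and $x\ge1$, let $\Psi_R(x)=x^3/(R+x)$. It lies between $\frac12\min(x^2,x^3/R)$ and $\min(x^2,x^3/R)$. We claim that, if $\mu^N_V\in\KK$,
\begin{equation}\label{PsiR}
\E_V\big\la\mu^N_s,\Psi_R(\la v\ra^2)\big\ra\le e^{-\lambda s}\|\mu^N_V\|_4+\frac C{1+R}.
\end{equation}
The case $R=0$ is {\bf(A1)}.

The function $\Psi=\Psi_R$ is increasing and convex on $(0,\infty)$. It satisfies $\Psi(ax)\le a^2\Psi(x)$ for $a\le1$, and $\Psi'(2x)\le C\Psi(x)/x$. Write $x=\la v\ra^2$, $x_*=\la v_*\ra^2$, and similarly $x',x_*'$. Decomposing $\sigma$ along $v-v_*$ and its orthogonal complement gives
\[
x'=c_\theta^2x+s_\theta^2x_*+Z,\qquad x_*'=s_\theta^2x+c_\theta^2x_*-Z,\qquad |Z|\le2\theta\sqrt{xx_*}.
\]
Suppose $x\ge x_*$. Then $x',x'_*\le2x$, and
\begin{align*}
\Psi(x')&\le c_\theta^4\Psi(x)+\Psi'(2x)(s_\theta^2x_*+|Z|),\\
\Psi(x'_*)&\le s_\theta^2\Psi(x)+c_\theta^2\Psi(x_*)+\Psi'(2x)|Z| .
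\end{align*}
Since $c_\theta^4+s_\theta^2-1=-c_\theta^2s_\theta^2$, we obtain, for either ordering of $x$ and $x_*$,
\[
\Delta\Psi\le-\tfrac12c_\theta^2s_\theta^2\big(\Psi(x)+\Psi(x_*)\big)+C\theta\Big(\Psi(x)\sqrt{x_*/x}+\Psi(x_*)\sqrt{x/x_*}\Big).
\]
For $\mu\in\KK$ it follows that
\[
\la Q(\mu,\mu),\Psi\ra\le\big\la\mu,(-2\lambda+Cx^{-1/2})\Psi\big\ra\le-\lambda\la\mu,\Psi\ra+\frac C{1+R}.
\]
The last step uses $\Psi\le C/(1+R)$ on bounded sets. Since $G^N\la\mu^N_V,\Psi\ra=\la Q(\mu^N_V,\mu^N_V),\Psi\ra$, Gronwall's lemma gives \eqref{PsiR}.

\subsection{Proof of (A2)}

Let $h$ be given by \eqref{hcoll}. Put $z=\la v\ra^2+\la v_*\ra^2$ and $w=v'-v=v_*-v'_*$, so that $|w|=s_\theta|v-v_*|$. For smooth $\psi$,
\[
|\la h,\psi\ra|=\Big|\int_0^1w\cdot\big[\nabla\psi(v+rw)-\nabla\psi(v'_*+rw)\big]\,dr\Big|\le C\theta z\sup_{|y|^2\le z}|\nabla^2\psi(y)| .
\]
Apply this to $e^{-iy\cdot\eta}$ and to $e^{-iy\cdot\eta}+\frac12(y\cdot\eta)^2$. For $D_0=\hat h/N$ we find
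\[
|D_0|_2\le C\theta z/N,\qquad |D_0-P_0|_3\le C\theta z^{3/2}/N .
\]
Take $\lambda<\lambda_4/2$ in Lemma~\ref{four}, and set $R_t=e^{2\lambda t}/\Xi^2$. Then
\[
|D_t|_2^2+|\Omega_t|_4\le C\theta^2N^{-2}\min(z^2,z^3/R_t).
\]
By \eqref{tensor},
\[
|\EE_t(V)|\le\frac{CW_0}N\big\la\mu^N_V,\Psi_{R_t}(\la v\ra^2)\big\ra .
\]
We now use \eqref{PsiR} with $R=R_{t-s}$:
\[
\int_0^t\E_V|\EE_{t-s}(V_s)|\,ds\le\frac{CW_0}N\Big(\|\mu^N_V\|_4+\int_0^\infty\frac{ds}{1+R_s}\Big).
\]
The last integral is at most $C(1+\log\Xi)$, which proves {\bf(A2)}.

\subsection{Proof of (A3), (A4) and (A5)}

Let $\mu$ be centered, and let $\mu'=\mu+\kappa$ be a probability with mean $a$. Suppose that $\mu$ and $\mu'$ have variance at most $3$, and that $|a|\le1$. Note that $|a|\le\|\kappa\|_1\le C$. Let $F,G$ be the Fourier transforms of the two solutions, and let $H$ be the linearized solution with $H_0=\hat\kappa$. We claim that, for $|\eta|\le\Xi$,
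\begin{equation}\label{gal}
|G_t-F_t|\le C\|\kappa\|_2\la\eta\ra^2,\qquad |G_t-F_t-H_t|\le C\|\kappa\|_2^2\la\eta\ra^4 .
\end{equation}

Apply Lemma~\ref{four} to $\mu$ and the centered translate of $\mu'$. Thus $D=e^{ia\cdot\eta}G-F$, and $D_0=\tilde H_0+E_0$ with
\[
\tilde H_0=\hat\kappa+i(a\cdot\eta)\hat\mu,\qquad E_0=(e^{ia\cdot\eta}-1-ia\cdot\eta)\hat\mu+(e^{ia\cdot\eta}-1)\hat\kappa .
\]
Taylor's formula gives $|\tilde H_0|_2\le C\|\kappa\|_2$ and $|E_0|_2\le C\|\kappa\|_1^2$. Hence $|D_t|_2\le C\|\kappa\|_2$, and the first bound in \eqref{gal} follows.

Since $\eta^++\eta^-=\eta$, the function $(a\cdot\eta)F_t$ solves the linearized equation. So the linearized solution starting from $\tilde H_0$ is $\tilde H=H+i(a\cdot\eta)F$. By \eqref{maxp} and \eqref{f1},
\[
|D_t-\tilde H_t|\le C\|\kappa\|_2^2(|\eta|^2+|\eta|^4).
\]
The second bound in \eqref{gal} now follows from the identity
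\[
G-F-H=(e^{-ia\cdot\eta}-1+ia\cdot\eta)F+(e^{-ia\cdot\eta}-1)D+(D-\tilde H).
\]

For {\bf(A3)}, take $\kappa=h/N$. Then $\|\kappa\|_2^2\le4\|h\|_4/N^2$, and we insert \eqref{gal} in \eqref{tensor}. For {\bf(A4)}, take $\kappa=f_0^R-f_0$, which satisfies $\|\kappa\|_2\le3e_R$. For {\bf(A5)}, apply \eqref{f2} with $\mu'=M_\mu$, and note that $\Xi\sum_j|\xi_j|^2\le W_0$. Theorem~\ref{thMM} is proved.

\section{Hard spheres and hard potentials}\label{s5}

\subsection{Statement of the result}

\begin{theo}\label{thHP}
Under {\bf(HP)}, assumptions {\bf(A1)}--{\bf(A5)} hold with $A=C\ell^2$, for every continuous $\varphi$ with $|\varphi|\le1$.
\end{theo}

Taking the supremum over $\varphi$ in Theorem~\ref{abs} then gives Theorem~\ref{main}(i). We use two published results.

\smallskip\noindent{\bf(R1)} \emph{Relaxation of measure solutions} (Lu and Mouhot \cite{LM2}, theorem ``Sharp exponential relaxation rate''). Suppose $d\ge3$, $0<\gamma\le\min(2,d-2)$ and $0<\inf b\le\sup b<\infty$. Then every conservative measure solution of positive variance satisfies
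\[
\|S_t\mu-M_\mu\|_2\le Ce^{-\lambda t}.
\]
The constants depend only on the kernel and, continuously, on the mean and variance of $\mu$. In particular they are uniform on $\KK$. This already gives {\bf(A5)}.

\smallskip\noindent{\bf(R2)} \emph{The spectral gap} \cite{Gr,BM}. For a Maxwellian $M$, the operator $L=2Q(M,\cdot)$ is self-adjoint and nonpositive on $\mathcal H=L^2(M^{-1}dv)$. Its null space is spanned by $M$, $v_iM$ and $|v|^2M$, and it has a spectral gap. By scaling, the gap is uniform over $M\in\KK$.

\smallskip
Throughout this section,
\[
p=2+\gamma,\qquad q=2+2\gamma\le4,
\]
so that $\|h\|_p^2\le\|h\|_2\|h\|_q$.

\subsection{Moments and proof of (A1)}

We need the following form of Povzner's inequality. For $k>2$, with $x=\la v\ra$ and $y=\la v_*\ra$,
\begin{equation}\label{pov}
\int B\,\Delta\la\cdot\ra^k\,d\sigma\le-c\,(x^{k+\gamma}+y^{k+\gamma})+C\,(x^ky^\gamma+x^\gamma y^k).
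\end{equation}
To prove it, assume $x\ge y$. The numbers $\la v'\ra^2$ and $\la v'_*\ra^2$ equal $\frac12(x^2+y^2)(1\pm s)$, where $|s|\le|\sigma\cdot n|$ and $n$ is the direction of $v+v_*$. By strict convexity and $\inf b>0$,
\[
\int b\,\Delta\la\cdot\ra^k\,d\sigma\le(\bar b-c)(x^2+y^2)^{k/2}-\bar b\,x^k\le-cx^k+Cx^{k-2}y^2 .
\]
Multiplying by $|v-v_*|^\gamma\in[x^\gamma-y^\gamma,(2x)^\gamma]$ gives \eqref{pov}.

For $\mu\in\KK$, \eqref{pov} and the inequalities of Young and H\"older yield
\begin{equation}\label{povQ}
\la Q(\mu,\mu),\la\cdot\ra^k\ra\le C-c\|\mu\|_{k+\gamma}\le C-c\|\mu\|_k^{1+\gamma/(k-2)} .
\end{equation}
Hence $\|S_t\mu\|_k\le C\big(1+\min(\|\mu\|_k,t^{-(k-2)/\gamma})\big)$. Writing $f_t=S_t\mu$ and $\Lambda=\|\mu\|_4$, we get in particular
\begin{equation}\label{mom}
\|f_t\|_p\le C\big(1+\min(\Lambda^{1/2},t^{-1})\big),\qquad \|f_t\|_q\le C\big(1+\min(\Lambda,t^{-2})\big).
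\end{equation}

For the particle system, \eqref{povQ} gives $\frac d{dt}\E_V\|\mu^N_t\|_4\le C-c\,\E_V\|\mu^N_t\|_{4+\gamma}$. This proves {\bf(A1)}. With Jensen's inequality it also gives, for $\mu^N_V\in\KK$,
\begin{equation}\label{momN}
\sup_{s\ge0}\int_s^{s+1}\E_V\|\mu^N_t\|_{4+\gamma}\,dt\le C\|\mu^N_V\|_4,\qquad \E_V\|\mu^N_1\|_4\le C .
\end{equation}

\subsection{The linearized flow on unit time intervals}\label{s53}

Let $\rho_t\in\KK$ be continuous in every $\MM_k$. Write $2Q(\rho,h)=-\nu h+Kh$, where
\begin{align*}
\nu(v)&=\bar b\int|v-v_*|^\gamma\rho(dv_*),\\
K\delta_v&=\iint B\,(\delta_{v'}+\delta_{v'_*}-\delta_{v_*})\,d\sigma\,\rho(dv_*).
\end{align*}
Let $\bar K$ be the same operator with $+\delta_{v_*}$ in place of $-\delta_{v_*}$.

Suppose that $h$ is $C^1$ in every $\MM_k$ and solves $\partial_th=2Q(\rho_t,h)+r_t$. Duhamel's formula for the term $-\nu h$ gives
\[
|h_{t'}|\le e^{-\int_t^{t'}\nu}|h_t|+\int_t^{t'}(\bar K|h_s|+|r_s|)\,ds .
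\]
Letting $t'\downarrow t$, we obtain for almost every $t$
\begin{equation}\label{kato}
\frac d{dt}\|h\|_k\le\iiint B\,\big(\Delta\la\cdot\ra^k+2\la v_*\ra^k\big)\,d\sigma\,\rho(dv_*)\,|h|(dv)+\|r\|_k .
\end{equation}
For $r=0$, using \eqref{pov} and Young's inequality when $k>2$, this gives
\begin{align}
\tfrac d{dt}\|h\|_0&\le C\|h\|_2,\label{k0}\\
\tfrac d{dt}\|h\|_2&\le C\|h\|_2+C\|\rho\|_p\|h\|_0,\label{k2}\\
\tfrac d{dt}\|h\|_k&\le-c\|h\|_{k+\gamma}+C\|\rho\|_{k+\gamma}\|h\|_0\qquad(k>2).\label{kk}
\end{align}

Uniqueness in $\MM_\infty$ follows from \eqref{kk}. For existence, expand Duhamel's formula in powers of $K$. The series is dominated by the positive series built from $\bar K$ and $|h_0|$. The partial sums of the latter satisfy $\partial_tu\le-\nu u+\bar Ku$, and hence \eqref{kk}. They are therefore bounded in every $\MM_k$, locally uniformly in time, and the series converges to a solution. This constructs $U_\mu(t,s)$.

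For $\mu\in\KK$ and $s\ge0$, define
\[
\omega(s)=\int_s^{s+1}\|f_t\|_p\,dt,\qquad \beta_s(h)=\|h\|_2+\omega(s)\|h\|_0 .
\]
By \eqref{mom},
\begin{equation}\label{om}
1\le\omega(s)\le C\min\big(\Lambda^{1/2},\,1+\log_+(1/s)\big).
\end{equation}

A direct use of Gronwall's lemma in \eqref{k2} would produce the factor $e^{C\omega(s)}$. In the next lemma $\omega(s)$ appears only linearly, and it multiplies only $\|h\|_0$. The idea of coupling two norms to absorb a coefficient of size $1/t$ comes from the uniqueness proof of Mischler and Wennberg \cite{MW}.

\begin{lem}\label{short}
Let $h_t=U_\mu(t,s)h$ and $\beta=\beta_s(h)$. For $s<t\le s+1$,
\begin{equation}\label{sh1}
\|h_t\|_2\le C\beta,\qquad \|h_t\|_0\le\|h\|_0+C(t-s)\beta,\qquad \|h_t\|_p\le\frac{C\beta}{t-s},
\end{equation}
and
\begin{equation}\label{sh2}
\|h_t\|_p\le\|h\|_p+C\Lambda^{1/2}\beta .
\end{equation}
\end{lem}

\begin{proof}
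Let $y(t)=\sup_{[s,t]}\|h_\cdot\|_2$. By \eqref{k0}, $\|h_t\|_0\le\|h\|_0+C(t-s)y(t)$. By \eqref{mom}, $(t-s)\|f_t\|_p\le C$. So \eqref{k2} gives
\[
\tfrac d{dt}\|h_t\|_2\le Cy(t)+C\|f_t\|_p\|h\|_0 .
\]
Gronwall's lemma yields $y\le C\beta$, and with it the first two bounds.

Put $\tau=t-s$. By \eqref{kk} with $k=p$,
\[
\tfrac d{dt}\big(\tau^2\|h_t\|_p\big)\le2\tau\|h_t\|_2^{1/2}\|h_t\|_q^{1/2}-c\tau^2\|h_t\|_q+C\tau^2\|f_t\|_q\|h_t\|_0 .
\]
Since $\tau^2\|f_t\|_q\le C$, the right-hand side is at most $C\|h_t\|_2\le C\beta$. This gives the third bound. Finally, \eqref{sh2} follows from \eqref{kk}, because $\int_s^{s+1}\|f_t\|_q\,dt\le C\Lambda^{1/2}$ by \eqref{mom}.
\end{proof}

\subsection{The linearized flow for large times}

We first treat the equilibrium. The splitting argument is that of \cite{Mo,GMM}. We include it because we need the conclusion for measures.

\begin{lem}\label{equil}
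For every Maxwellian $M\in\KK$ and every $h\in\MM_\infty$,
\[
\|e^{tL}h\|_p\le Ce^{-\lambda t}\|h\|_p+C|\mom(h)| .
\]
\end{lem}

\begin{proof}
Take $\rho=M$ in Section~\ref{s53}. Split $L=\mathcal A+\mathcal B$, with $\mathcal Ah=K(\mathbf 1_{|v|\le R}\,h)$. The semigroup $e^{t\mathcal B}$ is constructed in the same way as $U$.

Consider \eqref{kato} for $\mathcal B$, with $k=p$. The coefficient of $|h|(dv)$ is at most $C-c\la v\ra^q$ for $|v|>R$. For $|v|\le R$ it equals $-\nu(v)\la v\ra^p$, and $\nu\ge c$. So for a fixed large $R$,
\[
\|e^{t\mathcal B}h\|_p\le e^{-\lambda t}\|h\|_p .
\]

We next show that $\|\mathcal Ah\|_{\mathcal H}\le C\|h\|_0$. It suffices to bound $K\delta_v$ in $\mathcal H$ for $|v|\le R$. The term $\bar b\,|v-\cdot|^\gamma M$ is bounded in $\mathcal H$. Under $d\sigma$, both $v'$ and $v'_*$ are uniform on the sphere $\{w:(w-v)\cdot(w-v_*)=0\}$. This law is
\[
c_d\,|v-v_*|^{2-d}\,\delta\big((w-v)\cdot(w-v_*)\big)\,dw .
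\]
Since $b$ is bounded, integration in $v_*$ shows that the gain terms have density at most
\[
\frac C{|v-w|}\int_{w+(w-v)^\perp}M(v_*)\,|v-v_*|^{\gamma+2-d}\,dv_* .
\]
On this hyperplane $|v-v_*|\ge|w-v_*|$, and the exponent satisfies $1-d<\gamma+2-d\le0$. Conservation of energy in the frame of $M$ gives $M(v_*)\le C_RM(w)$, and hence $M(v_*)\le CM(w)^{3/4}M(v_*)^{1/4}$. The density is therefore at most $C|v-w|^{-1}M(w)^{3/4}$. This function is bounded in $\mathcal H$ because $d\ge3$.

The space $\mathcal H$ embeds in every $\MM_k$. By uniqueness, the semigroup given by {\bf(R2)} agrees with $e^{tL}$ on the domain of $L$, and then on $\mathcal H$ by density. Let $\pi h$ be the element of the null space of $L$ with $\mom(\pi h)=\mom(h)$. On $\mathcal H$, $\pi$ is the orthogonal projection onto the null space. Apply $I-\pi$ to
\[
e^{tL}h=e^{t\mathcal B}h+\int_0^te^{(t-s)L}\mathcal Ae^{s\mathcal B}h\,ds .
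\]
The two bounds above and {\bf(R2)} give $\|(I-\pi)e^{tL}h\|_p\le Ce^{-\lambda t}\|h\|_p$. Finally $\pi e^{tL}h=\pi h$, and $\|\pi h\|_p\le C|\mom(h)|$.
\end{proof}

\begin{lem}\label{long}
For $\mu\in\KK$, $h\in\MM_\infty$ and $t\ge s\ge0$,
\begin{equation}\label{lg}
\|U_\mu(t,s)h\|_2\le Ce^{-\lambda(t-s)}\beta_s(h)+C|\mom(h)| .
\end{equation}
For $t\ge s+1$, the same bound holds for $\|U_\mu(t,s)h\|_p$.
\end{lem}

\begin{proof}
Let $h_t=U_\mu(t,s)h$ and $M=M_\mu$. Suppose first that $s\ge1$, so that $\omega\le C$ from time $s$ on. By Lemma~\ref{short}, $\|h_{s+1}\|_p\le C\|h\|_2$, and $\|h_t\|_p\le C_T\|h\|_2$ on $[s+1,s+1+T]$. The same lemma, applied with $\mu=M$, bounds $e^{tL}$ by $C_T$ for the norm $\|\cdot\|_2$ when $t\le T$. By {\bf(R1)}, \eqref{mom} and interpolation, $\|f_t-M\|_p\le Ce^{-\lambda t}$ for $t\ge1$.

Now write $\partial_th=Lh+2Q(f_t-M,h)$, and use Duhamel's formula from time $s+1$. By \eqref{Qb} and Lemma~\ref{equil},
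\[
\|h_{s+1+T}\|_2\le\big(Ce^{-\lambda T}+C_Te^{-\lambda s}\big)\|h\|_2+C|\mom(h)| .
\]
Choose $T$, and then $s_0\ge1$, so that the bracket is at most $1/2$ for $s\ge s_0$. Both choices are independent of $\mu$. Since $\mom(h_t)$ is constant, iteration gives \eqref{lg} for $s\ge s_0$. Lemma~\ref{short} covers the remaining time intervals, which have bounded length.

For the last assertion, apply the third bound of \eqref{sh1} on $[t-\frac12,t]$, noting that $\omega(t-\frac12)\le C$.
\end{proof}

\subsection{Proof of (A2) and (A3)}

Let $\mu,\mu'\in\KK$, and let $f,g,\dd,\zeta$ be as in Section~\ref{s2}. Then
\begin{equation}\label{dz}
\partial_t\dd=2Q\big(\tfrac{f+g}2,\dd\big),\qquad \zeta_t=\int_0^tU_\mu(t,s)\,Q(\dd_s,\dd_s)\,ds .
\end{equation}
By \eqref{kk} and \eqref{Qb}, $\|\dd_t\|_q\le C'\|\dd_0\|_q$ and $\|\zeta_t\|_p\le C'\|\dd_0\|_q^2$. Here $C'$ depends on $t$ and on moments of $\mu$ and $\mu'$.

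Apply this to pairs of points on the segment $\mu_r=\mu+r(\mu'-\mu)$, which lies in $\KK$. It shows that $r\mapsto S_t\mu_r$ is differentiable in $\MM_p$, with derivative $U_{\mu_r}(t,0)\dd_0$. The mean value inequality then gives
\begin{equation}\label{mv}
\|\dd_t\|_k\le\sup_{0\le r\le1}\|U_{\mu_r}(t,0)\dd_0\|_k,\qquad 0\le k\le p .
\end{equation}

\begin{lem}[Second-order stability]\label{second}
Let $\mu$ and $\mu'=\mu+h/N$ belong to $\KK$, with $\|h\|_0\le4$. Put $Y=\|\mu\|_4+\|h\|_4$. Let $\iota(t)=e^{-\lambda t}$ if $\mom(h)=0$, and $\iota(t)=1$ otherwise. Then, for all $t\ge0$,
\[
\|\dd_t\|_2^2+\|\zeta_t\|_2\le C\,\iota(t)\,Y/N^2 .
\]
\end{lem}

\begin{proof}
We have $\|\mu_r\|_4\le Y$, $\|h\|_2\le2Y^{1/2}$ and $\|h\|_p\le Y$. By \eqref{om}, $\beta_0(h)\le CY^{1/2}$ along the whole segment. Lemma~\ref{long} and \eqref{mv} give
\[
N\|\dd_t\|_2\le C\iota(t)Y^{1/2}\quad(t\ge0),\qquad N\|\dd_t\|_p\le C\iota(t)Y^{1/2}\quad(t\ge1).
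\]
For $t\le1$, Lemma~\ref{short} and \eqref{mv} give
\[
N\|\dd_t\|_0\le4+CtY^{1/2},\qquad N\|\dd_t\|_p\le C\min\big(Y,\,Y^{1/2}/t\big).
\]
The product of the last two bounds is at most $CY$. Thus, for all $t$,
\[
\|Q(\dd_t,\dd_t)\|_2\le C\|\dd_t\|_0\|\dd_t\|_p\le C\,\iota(t)^2\,Y/N^2 .
\]
Since $\mom(Q(\dd_s,\dd_s))=0$, we deduce from \eqref{dz}, \eqref{lg} and \eqref{om} that
\[
\|\zeta_t\|_2\le\frac{CY}{N^2}\int_0^te^{-\lambda(t-s)}\big(1+\log_+(1/s)\big)\,\iota(s)^2\,ds\le\frac{C\,\iota(t)\,Y}{N^2}. \qedhere
\]
\end{proof}

By \eqref{tensor} and Lemma~\ref{second},
\[
|\RR_t(\mu,\mu')|\le\ell\|\zeta_t\|_0+\ell^2\|\dd_t\|_0^2\le C\ell^2\iota(t)\,Y/N^2 .
\]
This proves {\bf(A3)}.

For a collision increment \eqref{hcoll}, we have $\mom(h)=0$ and $\|h\|_4\le C(\la v\ra^4+\la v_*\ra^4)$. Since $B\le C(\la v\ra^\gamma+\la v_*\ra^\gamma)$, summing over pairs gives
\[
|\EE_t(V)|\le C\ell^2e^{-\lambda t}\,\|\mu^N_V\|_{4+\gamma}/N .
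\]
The first bound in \eqref{momN} now yields {\bf(A2)}.

\subsection{Proof of (A4)}

Let $R_n=2^nR$, and let $g^{(n)}=f_0^{R_n}\in\KK$. Let $a_n$ be the energy of $f_0$ in the shell $\{R_n<|v|^2\le R_{n+1}\}$, so that $\sum_{n\ge0}a_n=e_R$. The difference $h=g^{(n+1)}-g^{(n)}$ satisfies
\[
\|h\|_2\le3a_n,\qquad \|h\|_0\le2a_n/R_n .
\]
On the segment joining $g^{(n)}$ to $g^{(n+1)}$, the fourth moment is at most $CR_n$. So by \eqref{om},
\[
\beta_0(h)\le3a_n+CR_n^{1/2}a_n/R_n\le Ca_n .
\]
Lemma~\ref{long} and \eqref{mv} give $\sup_t\|S_tg^{(n+1)}-S_tg^{(n)}\|_2\le Ca_n$.

Thus $S_tg^{(n)}$ converges in $\MM_2$, uniformly in $t$. By \eqref{Qb}, the limit is a conservative solution with initial datum $f_0$, and by uniqueness it equals $S_tf_0$. Summing over $n$, we get
\[
\sup_{t\ge0}\|S_tf_0-S_tf_0^R\|_2\le Ce_R .
\]
This gives {\bf(A4)} and completes the proof of Theorem~\ref{thHP}.

\section{Optimality and complements}\label{s6}

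\subsection{Optimality in $N$: proof of Theorem \ref{main}(iii)}

Let $\psi(v)=e^{-|v|^2}$, and define
\[
\chi(x)=(1+2x/d)^{-d/2},\qquad \Gamma(x)=\chi(x)-\chi(1)-\chi'(1)(x-1)\ge0 .
\]
Fix $e_*$ such that $\Gamma\ge2$ on $[e_*,\infty)$. Given a configuration $V$, let $u$, $e$ and $T=e-|u|^2$ be the mean, energy and variance of $\mu^N_V$. Let $M_V$ be the corresponding Maxwellian, with $M_V=\delta_u$ if $T=0$. Since $\chi$ is decreasing and at most $1$,
\begin{equation}\label{Mpsi}
\la M_V,\psi\ra=\chi(T)\exp\Big(-\frac{|u|^2}{1+2T/d}\Big)\ge\chi(e)-|u|^2 .
\end{equation}
Put $X_t(V)=\E_V\la\mu^N_t,\psi\ra\ge0$.

\smallskip\noindent{\sl Step 1. Relaxation from a fixed configuration.}
Suppose that $e\le e_*$ and $T>0$. Normalizing $V$ replaces $t$ by $t'=T^{\gamma/2}t$, and $\psi$ by $\psi(u+\sqrt T\,\cdot)$. This function is bounded by $1$. It is also a superposition of plane waves, with a weight whose moments of order at most five are bounded in terms of $e_*$. All the quantities $\Phi_t$, $\RR_t$, $\EE_t$ are linear in $\varphi$. So {\bf(A2)} and {\bf(A5)} hold for this function with $\ell=1$ and $A=C$, under {\bf(HP)} and under {\bf(MM)}.

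A normalized configuration has $\|\mu^N_V\|_4\le CN$. By {\bf(A1)}, the expected fourth moment at time $t'/2$ is at most $C(1+Ne^{-\lambda t'/2})$. Restart the process at that time, and apply \eqref{duh}, {\bf(A2)} and {\bf(A5)} on the remaining interval. This gives
\[
|X_t(V)-\la M_V,\psi\ra|\le\frac CN+r_t(V),\qquad r_t(V)=\min\big(1,\,CNe^{-\lambda T^{\gamma/2}t/2}\big).
\]
If $T=0$ the configuration does not move, and the bound holds with $r_t(V)=0$.

\smallskip\noindent{\sl Step 2. Averaging over the configuration.}
If $e>e_*$, then $X_t(V)\ge0\ge\chi(e)-\Gamma(e)/2$. Together with Step 1 and \eqref{Mpsi}, this shows that for every $V$
\[
X_t(V)\ge\chi(e)-\tfrac12\Gamma(e)-|u|^2-C/N-r_t(V).
\]
Under $f_0^{\otimes N}$ we have $\E e=1$ and $\E|u|^2=1/N$. In particular $\E\chi(e)=\chi(1)+\E\Gamma(e)$. Also $\E r_t\to0$ as $t\to\infty$, by dominated convergence.

On the other hand, $\la f_t,\psi\ra\to\chi(1)$. To see this, apply {\bf(A4)}, then {\bf(A5)} to $f_0^R$, and let $R\to\infty$. Under {\bf(MM)}, both convergences are uniform in the cutoff. Therefore
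\[
\liminf_{t\to\infty}\la\Pi_1f^N_t-f_t,\psi\ra\ge\tfrac12\E\Gamma(e)-C/N .
\]

\smallskip\noindent{\sl Step 3. The energy fluctuation.}
We have $\chi(x)=\int_0^\infty\exp(-xz)\,\varrho(dz)$, where $\varrho$ is the law of $|w|^2$ under the normalized Maxwellian. Let
\[
j(y)=\exp(-y)-1+y\ge c\min(y^2,|y|).
\]
By independence, the identity $\la f_0,|v|^2\ra=1$ and Bernoulli's inequality,
\begin{align*}
\E\Gamma(e)&=\int\exp(-z)\Big[\Big(1+\Big\la f_0,j\Big(\frac{z(|v|^2-1)}N\Big)\Big\ra\Big)^N-1\Big]\varrho(dz)\\
&\ge N\int_1^2\exp(-z)\Big\la f_0,j\Big(\frac{z(|v|^2-1)}N\Big)\Big\ra\,\varrho(dz)\\
&\ge c\int_{|v|^2\ge2}|v|^2\min\big(1,|v|^2/N\big)\,df_0\ \ge\ c\,(\eps_N-4/N).
\end{align*}
This proves (iii). \qed

\subsection{Optimality in $\ell$: proof of Theorem \ref{main}(iv)}

The gain part of $Q(f,f)$ has no atoms. By Duhamel's formula, $f_t$ therefore has no atoms outside $\{\pm a\}$. So $f_1^{\otimes\ell}$ gives zero mass to the set
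\[
\mathcal Z=\big\{v_i=-v_j\notin\{\pm a\}\text{ for some }i<j\le\ell\big\}.
\]

Call a pair of particles \emph{isolated} if they start with opposite velocities and, during $[0,1]$, collide exactly once with each other and never with another particle. At time $1$, their velocities are almost surely opposite and outside $\{\pm a\}$.

Two given particles start with opposite velocities with probability $1/2$. Until one of them meets a third particle, their velocities remain opposite unit vectors. During that time they collide with each other at rate $2^\gamma\bar b/N$. They collide with other particles at total rate at most
\[
\frac{2\bar b}N\sum_k(1+|v_k|)\le4\bar b .
\]
So a given pair is isolated with probability at least $c/N$. Isolated pairs are disjoint, so their number $J$ satisfies $J\le N/2$ and $\E J\ge cN$. Hence $\PP(J\ge cN)\ge c$, for a smaller $c$.

By exchangeability, given $J$, the isolated pairs form a uniformly random family of $J$ disjoint pairs. Let $I$ be the number of them contained in $\{1,\dots,\ell\}$. Then
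\[
m:=\E[I\mid J]=J\,\frac{\ell(\ell-1)}{N(N-1)},\qquad \E[I(I-1)\mid J]\le m^2 .
\]
The Cauchy--Schwarz inequality gives $\PP(I\ge1\mid J)\ge m/(1+m)$. Thus
\[
\Pi_\ell f^N_1(\mathcal Z)\ge\PP(I\ge1)\ge c\min(1,\ell^2/N),
\]
which proves (iv). \qed

\subsection{Relaxation in total variation}

The same estimates give a strong form of the relaxation at a rate independent of $N$ that Kac sought. In Wasserstein distance such results are in \cite{MM13,He}. No chaoticity of the initial law is needed here.

\begin{cor}
Assume {\bf(HP)}. Let $f^N_0$ be any symmetric probability on $\{\sum_iv_i=0,\ \sum_i|v_i|^2=N\}$, and let $M$ be the normalized Maxwellian. Then, for all $t\ge0$ and $\ell\le N$,
\[
\|\Pi_\ell f^N_t-M^{\otimes\ell}\|_{TV}\le C\Big(\ell\,e^{-\lambda t}+\frac{\ell^2}N\Big),
\]
where $C$ and $\lambda$ depend only on $d$ and $B$.
\end{cor}

\begin{proof}
We may assume $t\ge1$. By \eqref{momN}, $\E\|\mu^N_1\|_4\le C$. Restart the process at time $1$. Lemma~\ref{compare} and {\bf(A2)} give
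\[
\big\|\Pi_\ell f^N_t-\E\,(S_{t-1}\mu^N_1)^{\otimes\ell}\big\|_{TV}\le C\ell^2/N .
\]
By {\bf(R1)}, $\|(S_{t-1}\mu^N_1)^{\otimes\ell}-M^{\otimes\ell}\|_{TV}\le C\ell e^{-\lambda t}$ almost surely.
\end{proof}

\end{document}
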